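\documentclass[11pt]{amsart}

\usepackage{mathpazo}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\mh}{\widehat m}

\begin{document}

\title[Singularity of harmonic measure in rank two and three]{Singularity of harmonic measure for non-uniform lattices of rank two and three.}
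\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Random walks, harmonic measure, higher rank lattices, singularity conjecture.}
\subjclass[2020]{22E40, 60B15, 60G50, 37A17}

\begin{abstract}
We study finitely supported, Zariski dense random walks on irreducible non-uniform lattices of real rank two or three, such as $SL(3,\Z)$, $SL(4,\Z)$, $Sp(4,\Z)$ and $Sp(6,\Z)$.
We prove that the harmonic measure of every such walk on the flag manifold is singular, as conjectured by Kaimanovich-Le Prince.
In rank two we also prove that its Hausdorff dimension is less than the dimension of the flag manifold.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{harmonic measure} of a random walk on a semisimple Lie group $G$, first studied by Furstenberg, is the distribution of the limit of a sample path in the flag manifold $\cF=G/P$.
Call the step distribution $\mu$ \emph{Zariski dense} if its support generates a subgroup that is Zariski dense in the adjoint group.
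In this case the harmonic measure $\nu$ is the only $\mu$-stationary probability measure on $\cF$.
It follows that $\nu$ is either absolutely continuous or singular with respect to Lebesgue measure.

Furstenberg constructed infinitely supported random walks on lattices for which $\nu$ is absolutely continuous.
See \cite{Fur}.
Kaimanovich-Le Prince \cite{Kai-LeP} conjectured that finite support forces singularity.
This fails for dense subgroups, by B\'ar\'any-Pollicott-Simon \cite{Bar-Pol-Sim} and Bourgain \cite{Bou}.
The statement for discrete subgroups is now known as the \emph{singularity conjecture}.
Our starting point is the work of Azemar-Gadre-Jeffreys \cite{Aze-Gad-Jef}.
They showed that harmonic measures for hyperbolic space and Teichm\"uller space share the statistical hyperbolicity of Lebesgue measure, a result whose interest depends on harmonic measures being singular.

Much is known in rank one.
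Guivarc'h-Le Jan \cite{Gui-LeJ} proved singularity for non-uniform Fuchsian lattices.
See \cite{Gek-Tio} and \cite{Ran-Tio} for higher dimensions, and \cite{Gad} for mapping class groups.
Uniform Fuchsian lattices were settled recently by B\'enard \cite{Ben} and by Kosenko-Tiozzo \cite{Kos-Tio}.
Bogachev \cite{Bog} then treated many uniform real hyperbolic lattices, including all those in dimension three.

In higher rank, the known results concern infinite covolume.
Kim-Zimmer \cite{Kim-Zim} proved that $\nu$ is singular if $G$ has property (T) and the support of $\mu$ generates a Zariski dense discrete subgroup of infinite covolume.
Lee-Tiozzo-Van Limbeek \cite{Lee-Tio-Van} proved this independently for symmetric $\mu$.
To our knowledge, the conjecture has not been proved for any irreducible lattice of higher rank, and in particular not for $SL(3,\Z)$.

We prove the following.

\begin{theorem}\label{t:main}
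Let $G$ be a connected semisimple Lie group of real rank two or three, with finite centre and no compact factors.
Let $\Gamma$ be an irreducible non-uniform lattice in $G$.
Then the harmonic measure of every finitely supported, Zariski dense probability measure on $\Gamma$ is singular with respect to Lebesgue measure on $\cF$.
\end{theorem}

The measure need not be symmetric, and its support need not generate $\Gamma$.
The theorem covers $SL(3,\Z)$, $SL(4,\Z)$ and the Hilbert modular groups of totally real quadratic and cubic fields.
It also covers $Sp(4,\Z)$ and $Sp(6,\Z)$, and thus the action on homology of Zariski dense random walks on the mapping class groups of genus two and three.
Together with the theorem of Kim-Zimmer it gives:

\begin{corollary}\label{c:simple}
Let $G$ be a connected simple Lie group of real rank two or three with finite centre, for instance $SL(3,\R)$ or $SL(4,\R)$.
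The singularity conjecture holds for every Zariski dense discrete subgroup of $G$ that is not cocompact.
\end{corollary}

In rank two we obtain more.
Let $h$ be the asymptotic entropy of the walk, let $\lambda$ be its Lyapunov vector, and let $2\rho$ be the sum of the positive roots with multiplicity.

\begin{theorem}\label{t:dimension}
In the setting of Theorem~\ref{t:main}, suppose that $G$ has real rank two.
Then $h<2\rho(\lambda)$, and the harmonic measure gives full mass to a set of Hausdorff dimension less than $\dim\cF$.
\end{theorem}

For $SL(3,\Z)$ this says that $h<2(\lambda_1-\lambda_3)$ and $\dim\nu<3$.
Our arguments do not settle the conjecture for uniform lattices or in rank at least four, and they do not give a dimension drop in rank three.

\subsection{Strategy of the proof}
The rank one proofs for non-uniform lattices rest on the distortion of the word metric in the cusp.
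That tool is lost in higher rank, where irreducible lattices are undistorted \cite{Lub-Moz-Rag}.
Instead, we assume that $\nu$ is absolutely continuous and derive two properties that turn out to be incompatible.

A bi-infinite sample path determines a maximal flat, of dimension equal to the rank $r$.
Within this flat it traces a path with drift $\lambda$ and diffusive fluctuations.
Project the flat to $\Gamma\backslash G$, and evaluate a test function of mean zero along it.
We show that the expected value decays exponentially in the distance from the path.
So the path creates a well defined bias $b$ per unit length.
A box of length $n$ and width of order $\sqrt n$ collects a total bias $bn$.
For a Haar random flat, the integral over this box has fluctuations of order at most $n^{(r+1)/4}$.
When $r\leqslant3$, absolute continuity therefore forces $b=0$ for every test function.
We call this the \emph{balance property}.

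Balance implies that the $\nu$-measure of a small ball exceeds its Lebesgue measure by at most a power of a logarithm.
Using the cusp and the finite support, we deduce that small neighbourhoods of rational points carry far too little mass.
In the flat, such a neighbourhood appears as an obstacle that the path almost never meets head on.
We call this the \emph{absorption property}.
It holds in both directions of time.

One obstacle does not contradict balance, because the mass that is missing in front of it might pass to the side.
So we place two obstacles one after the other.
After rescaling, balance for the pair says that the convolution of two compactly supported profiles vanishes.
By absorption neither profile is zero, and this is impossible.

The box argument is modelled on strong disorder for directed polymers in one and two transverse dimensions.
See \cite{Car-Hu}, \cite{Com-Shi-Yos}, and especially the change of measure of Lacoin \cite{Lac}.
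For the decay away from the path, we combine the Cauchy-Schwarz inequality with mixing, as in Venkatesh \cite{Ven}.
The principle that a spectral gap turns almost full dimension into equidistribution appears, for example, in B\'enard-He \cite{Ben-He}.

\section{Preliminaries}

Dividing by the centre changes neither $\nu$ nor $h$, so we assume that $G$ has trivial centre.
Throughout, $G$ has rank $r\geqslant2$, the lattice $\Gamma$ is irreducible and non-uniform, and $\mu$ is finitely supported and Zariski dense.
The letters $C$ and $c$ denote positive constants that may change from line to line.
They depend on $G,\Gamma,\mu$ and on parameters that have been explicitly fixed.

\subsection{Background on semisimple groups}
Fix an Iwasawa decomposition $G=KAN$.
Let $\fa$ be the Lie algebra of $A$, let $\fa^+$ be the closed positive chamber, and write $a_t=\exp t$.
Let $M$ be the centraliser of $A$ in $K$, and put $P=MAN$ and $P^-=MAN^-$.
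Let $k_0\in K$ represent the longest element of the Weyl group, and let $\iota=-\Ad(k_0)|_{\fa}$.
We write $\kappa:G\to\fa^+$ for the Cartan projection and $|g|=|\kappa(g)|$.
The set $\{|g|\leqslant R\}$ has Haar measure at most $Ce^{CR}$ and contains at most $Ce^{CR}$ points of $\Gamma$.
Distances in $G$ refer to a left-invariant Riemannian metric.

We say that $t\in\fa$ is \emph{$D$-deep} if $\alpha(t)\geqslant D$ for every simple root $\alpha$.
For such $t$, with $D\geqslant0$, and for $u\in N$ and $v\in N^-$,
\begin{equation}\label{e:contract}
d(a_{-t}ua_t,e)\leqslant Ce^{C|u|-D},\qquad d(a_tva_{-t},e)\leqslant Ce^{C|v|-D}.
\end{equation}
We say that $t$ is \emph{$D$-mixed} if $\alpha(t)\leqslant-D$ and $\beta(t)\geqslant D$ for some simple roots $\alpha,\beta$.

Flag manifolds carry $K$-invariant Riemannian metrics and the $K$-invariant probability measure $\Leb$.
For $\xi\in\cF$, choose $k(\xi)\in K$ with $\xi=k(\xi)P$.
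The Iwasawa cocycle is defined by $gk(\xi)\in Ka_{\sigma(g,\xi)}N$.
It satisfies $|\sigma(g,\xi)|\leqslant|g|$, and the Jacobian of $g$ at $\xi$ is $e^{-2\rho(\sigma(g,\xi))}$.
Both $g$ and $\sigma(g,\cdot)$ are $Ce^{C|g|}$-Lipschitz on $\cF$.
The density $J_g$ of $g_*\Leb$ is at most $e^{2\rho(\kappa(g))}$.

We identify $\cF^-=G/P^-$ with $\cF$ by $gP^-\mapsto gk_0P$.
Flags $\eta=kP^-$ and $\xi$, where $k\in K$, are \emph{opposite} if $\xi=kvP$ for some $v\in N^-$.
We then put
\[
g(\eta,\xi)=kvM\in G/M.
\]
For other pairs we set $|g(\eta,\xi)|=\infty$.
We need two facts about this map.
\begin{itemize}
\item[(G1)] If $|g(\eta,\xi)|\leqslant R$, then the map is defined and $Ce^{CR}$-Lipschitz on the ball of radius $ce^{-CR}$ about $(\eta,\xi)$.
\item[(G2)] The map $(\eta,\xi,s)\mapsto g(\eta,\xi)a_s$ sends $\Leb\times\Leb\times ds$ to a measure with density $\Theta^-\Theta^+$ with respect to Haar measure.
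Here $\Theta^-$ is right $N^-$-invariant, $\Theta^+$ is right $N$-invariant, and $\Theta^\pm(g)\leqslant Ce^{C|g|}$.
\end{itemize}
The first follows from the bound $\|\Ad g\|\leqslant e^{C|g|}$.
For the second, Haar measure in the coordinates $g=kva_s$ is $dk\,dv\,ds$, while $\Leb$ is a multiple of $e^{-2\rho(\sigma(v,eP))}dv$.
So up to a constant $\Theta^-(g)=e^{2\rho(s)}$ and $\Theta^+(g)=e^{-2\rho(\sigma(g,eP))}$.
Note that $s$ is a right $N^-$-invariant function of $g$.

\subsection{Background on lattices}
Let $X=\Gamma\backslash G$, with invariant probability measure $m$.
For a function $\varphi$ on $X$, put $(g\varphi)(x)=\varphi(xg)$.
Let $\|\varphi\|_d$ be the largest supremum norm of a derivative of $\varphi$ of order at most $d$, taken along a fixed basis of left-invariant vector fields.
Then $\|\varphi\psi\|_d\leqslant C\|\varphi\|_d\|\psi\|_d$ and $\|g\varphi\|_d\leqslant Ce^{C|g|}\|\varphi\|_d$.

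\begin{lemma}\label{l:mixing}
For each $j\geqslant1$ there are $d,C,c$ with the following property.
If $m(\varphi_0)=0$ and $|g_0^{-1}g_i|\geqslant R$ for $1\leqslant i\leqslant j$, then
\[
\Big|m\Big(\prod_{i=0}^jg_i\varphi_i\Big)\Big|\leqslant Ce^{-cR}\prod_{i=0}^j\|\varphi_i\|_d.
\]
\end{lemma}

\begin{proof}
The action on $X$ has strong spectral gap, by \cite[Theorem 1.12]{Kle-Mar}.
Bj\"orklund-Einsiedler-Gorodnik deduce from this that for smooth compactly supported functions
\[
\Big|m\Big(\prod g_i\varphi_i\Big)-\prod m(\varphi_i)\Big|\leqslant C\exp\Big(-c\min_{i\neq i'}|g_i^{-1}g_{i'}|\Big)\prod\mathcal S_d(\varphi_i),
\]
where $\mathcal S_d$ is a weighted Sobolev norm.
See \cite[Theorem 1.1]{Bjo-Ein-Gor}.
On functions supported within distance $s$ of a base-point, $\mathcal S_d\leqslant Ce^{Cs}\|\cdot\|_d$.
The rest of $X$ has measure at most $Ce^{-cs}$, by \cite[Section 5]{Kle-Mar}.
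Cutting off at a radius that is a small multiple of the minimum above gives the same estimate with $\|\cdot\|_d$, and with no condition on supports.

Now use induction on $j$.
If $|g_i^{-1}g_{i'}|\leqslant\epsilon R$ for distinct $i,i'\geqslant1$, merge these two factors at a cost $Ce^{C\epsilon R}$.
For small $\epsilon$ the inductive bound absorbs this cost.
If there is no such pair, apply the estimate above.
\end{proof}

Let $\cC$ be the algebra of smooth, real, right $M$-invariant functions on $X$ for which all the norms $\|\cdot\|_d$ are finite.
We fix $d\geqslant1$ that works in Lemma~\ref{l:mixing} for all $j\leqslant7$, and write $\|\cdot\|=\|\cdot\|_d$.

By the arithmeticity theorem \cite{Mar}, the non-uniform lattice $\Gamma$ is commensurable with the integer points of a rational form of $G$, and this form has a proper rational parabolic subgroup $Q$.
We choose the Iwasawa decomposition so that $P\subset Q$, and put $q=\dim G/Q$.
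Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $Q$.
Let $2\rho_Q$ be the sum of its roots with multiplicity, and let $\mathbf v$ be a unit vector spanning $\bigwedge^q\mathfrak u\subset\bigwedge^q\mathfrak g$.
For $k\in K$, the Jacobian of $g$ on $G/Q$ is
\[
\Jac_Q(g,kQ)=\|gk\mathbf v\|^{-1}=e^{-2\rho_Q(\sigma(g,kP))}.
\]
A multiple of $\mathbf v$ is integral, so the orbit $\Gamma\mathbf v$ stays away from zero.
Hence
\begin{equation}\label{e:cusp}
\sup_{\gamma\in\Gamma}\Jac_Q(\gamma,eQ)<\infty.
\end{equation}
This is all that we use about the cusp.

\subsection{Random walks on lattices}
Let $\omega=(\gamma_i)_{i\in\Z}$ be independent steps with law $\mu$, and let $\theta$ be the shift.
Put $w_0=e$, $w_n=\gamma_1\cdots\gamma_n$ and $w_{-n}=\gamma_0^{-1}\cdots\gamma_{1-n}^{-1}$.
The law of $w_n$ is the convolution power $\mu^n$.
We call $(\gamma_i)_{i\leqslant0}$ the \emph{past} and $(\gamma_i)_{i>0}$ the \emph{future}.
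The Shannon entropy of $\mu^n$ is at least $nh$, and $-\frac1n\log\mu^n(w_n)\to h$ almost surely.
See \cite{Kai-Ver}.

We use the following classical results of Furstenberg, Guivarc'h-Raugi, Goldsheid-Margulis, Le Page and Guivarc'h.
See \cite[Chapters 10, 13 and 14]{Ben-Qui}.
\begin{itemize}
\item[(R1)] There is a unique stationary probability measure $\nu$ on $\cF$.
The vector $\lambda=\iint\sigma\,d\mu\,d\nu$ lies in the interior of $\fa^+$, and $\kappa(w_n)/n\to\lambda$ almost surely.
\item[(R2)] For all $\xi,\xi'\in\cF$ and $n\geqslant0$, we have $\E\,d(w_n\xi,w_n\xi')\leqslant Ce^{-cn}$.
\item[(R3)] For all $\eta\in\cF^-$ and $s\geqslant0$, we have $\nu\{\xi:|g(\eta,\xi)|\geqslant s\}\leqslant Ce^{-cs}$.
\end{itemize}
Here (R3) is the H\"older regularity of $\nu$ near hyperplanes, applied in the fundamental proximal representations.
By (R2), the Poisson equation for the Lipschitz function $\xi\mapsto\E\,\sigma(\gamma_1,\xi)-\lambda$ has a bounded solution.
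So $\sigma(\gamma_j\cdots\gamma_1,\xi)-j\lambda$ stays within bounded distance of a martingale with bounded increments.
Azuma's inequality gives, uniformly in $\xi$,
\begin{equation}\label{e:azuma}
\Prob\Big(\max_{0\leqslant j\leqslant n}|\sigma(\gamma_j\cdots\gamma_1,\xi)-j\lambda|\geqslant s\Big)\leqslant Ce^{-cs^2/n}.
\end{equation}

The same statements hold for the reflected measure $\hat\mu(\gamma)=\mu(\gamma^{-1})$.
It has entropy $h$ and Lyapunov vector $\iota\lambda$, and we write $\hat\nu$ for its stationary measure.
Put
\[
H=2\rho(\lambda)=2\rho(\iota\lambda).
\]

\subsection{The sample path in its flat}
Let $\xi^+\in\cF$ and $\xi^-\in\cF^-$ be the forward and backward limits of the sample path.
They are functions of the future and of the past respectively, with laws $\nu$ and $\hat\nu$.
They are almost surely opposite, and $\xi^\pm(\theta^n\omega)=w_n^{-1}\xi^\pm(\omega)$.
Define
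\[
\bx=\Gamma g(\xi^-,\xi^+)\in X/M,\qquad \bx_n=\bx\circ\theta^n,\qquad \sigma_n=\iota\sigma(w_n^{-1},\xi^-)\qquad(n\in\Z).
\]
Write $\xi^-=k^-P^-$ with $k^-\in K$.
Then $w_n^{-1}k^-\in Ka_{-\sigma_n}N^-$, and therefore
\begin{equation}\label{e:shift}
\bx_n=\bx a_{\sigma_n}.
\end{equation}
The increments $\sigma_n-\sigma_{n-1}$ are stationary and bounded, and each depends only on the steps up to time $n$.
By \eqref{e:azuma} for $\hat\mu$ and stationarity,
\begin{equation}\label{e:path}
\Prob\Big(\max_{|j|\leqslant n}|\sigma_j-j\lambda|\geqslant s\Big)\leqslant Ce^{-cs^2/n}.
\end{equation}
Far in the negative chamber, the flat is almost determined by the past.
Indeed, if $-t$ is $D$-deep and $\psi\in\cC$, then \eqref{e:contract} and (R3) give
\begin{equation}\label{e:past}
\E\big[\,|\psi(\bx a_t)-\psi(\Gamma k^-a_t)|\ \big|\ \text{past}\,\big]\leqslant Ce^{-cD}\|\psi\|.
\end{equation}

Let $\ell$ be the multiple of the sum of the simple roots that has $\ell(\lambda)=1$, and let $\fh=\ker\ell$.
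Every non-zero $z\in\fh$ is $c|z|$-mixed.
We normalise Lebesgue measure on $\fa$ so that $dt=ds\,dz$ for $t=s\lambda+z$.
Put
\[
\tau_k=\max_{j\leqslant k}\ell(\sigma_j)-\max_{j<k}\ell(\sigma_j).
\]
This sequence is stationary, non-negative and bounded, and $\tau_0$ is a function of the past.
Since $\ell(\sigma_k)/k\to1$, its mean is one.
So the formula
\[
\mh(\varphi)=\E\int_{-\tau_0}^0\varphi(\bx a_{s\lambda})\,ds
\]
defines a probability measure $\mh$ on $X/M$.

For $t\in\fa$, let $n(t)$ be the least $k\in\Z$ with $\ell(\sigma_k)\geqslant\ell(t)$.
Then $n(t)=k$ exactly when $-\tau_k<\ell(t-\sigma_k)\leqslant0$.
By \eqref{e:shift}, for a bounded Borel set $\cB\subset\fa$,
\begin{equation}\label{e:slabs}
\int_{\cB}\varphi(\bx a_t)\,dt=\sum_{k\in\Z}\int_{\fa}\one_{\{-\tau_k<\ell(y)\leqslant0\}}\,\one_{\cB}(\sigma_k+y)\,\varphi(\bx_ka_y)\,dy.
\end{equation}

\subsection{Balance and absorption}
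We can now state the two properties.

\begin{definition}[Balance property]\label{d:balance}
The measure $\mu$ has the balance property if for every $\varphi\in\cC$ the integral
\[
b(\varphi)=\int_{\fh}\big(\mh(a_z\varphi)-m(\varphi)\big)\,dz
\]
converges absolutely and equals zero.
\end{definition}

For the second property, let $T\geqslant1$ and $\delta=e^{-T}$.
For $R\geqslant1$ and $t\in\fa$, put
\begin{gather*}
\Omega_R=\{\Gamma g:|g|\leqslant R\text{ and }d(gQ,eQ)\leqslant R\delta\},\\
E_R(t)=\{\xi\in\cF:\Gamma k(\xi)a_t\in\Omega_R\},\qquad V_R(t)=\delta^{-q}\nu(E_R(t)).
\end{gather*}
We suppress $T$ from this notation.
The set $\Omega_R$ is right $M$-invariant and has measure comparable to $\delta^q$.
For $p\in P$ we have $\Omega_R\,p\subset\Omega_{R+|p|}$.

\begin{definition}[Absorption property]\label{d:absorb}
The measure $\mu$ has the absorption property if for all $R,L\geqslant1$ there are $C,c>0$ such that for all $T\geqslant1$:
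\begin{itemize}
\item[(a)] $V_R(t)\leqslant CT^r$ whenever $t\in\fa^+$ and $|t|\leqslant LT$;
\item[(b)] $V_R(t)\leqslant Ce^{-cT}$ whenever $|t-LT\lambda|\leqslant cT$.
\end{itemize}
\end{definition}

For $\hat\mu$, the definition is read with $\hat\nu$ and $\iota\lambda$ in place of $\nu$ and $\lambda$.

\section{Derivation of the Balance and Absorption Properties}

\subsection{Entropy and densities}
We begin with a standard covering argument.
Compare \cite{Kai-LeP}.

\begin{lemma}\label{l:entropy}
If $h<H$, then $\nu$ gives full mass to a set of Hausdorff dimension less than $\dim\cF$.
\end{lemma}

\begin{proof}
Let $\epsilon=(H-h)/3$.
Let $Y_n$ be the set of points $\gamma\xi$ with $\mu^n(\gamma)\geqslant e^{-(h+\epsilon)n}$ and $2\rho(\sigma(\gamma,\xi))\geqslant(H-\epsilon)n$.
Since $\nu=\mu^n*\nu$, we have $\nu(Y_n)\to1$.
There are at most $e^{(h+\epsilon)n}$ such $\gamma$, and they satisfy $|\gamma|\leqslant Cn$.
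For large $C_1$, the $e^{-C_1n}$-neighbourhood of $Y_n$ lies in the set defined in the same way with $(H-\epsilon)n-1$ in place of $(H-\epsilon)n$.
So this neighbourhood has Lebesgue measure at most $e^{1-\epsilon n}$.
Hence $Y_n$ is covered by $Ce^{(C_1\dim\cF-\epsilon)n}$ balls of radius $e^{-C_1n}$.
Along a sparse subsequence, $\liminf Y_n$ has full measure, and its dimension is at most $\dim\cF-\epsilon/C_1$.
\end{proof}

\emph{For the rest of this section we assume that $h\geqslant H$.}
Let $Z_n=\sum_\gamma\mu^n(\gamma)J_\gamma$ be the density of $\mu^n*\Leb$.

\begin{lemma}\label{l:density}
For every $\epsilon>0$ there are $C,c>0$ such that
\[
\int_{\{Z_n>e^{\epsilon n}\}}Z_n\,d\Leb\leqslant Ce^{-cn}.
\]
The same holds for $\hat\mu$.
\end{lemma}

\begin{proof}
In this proof $C$ and $C_1$ are independent of $\epsilon$.
Let $\mathcal T_\gamma f=J_\gamma\cdot(f\circ\gamma^{-1})$, and extend linearly to measures on $\Gamma$.
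The operator $\mathcal T_\gamma$ is an isometry of $L^1(\cF)$.
It equals $J_\gamma^{1/2}\pi(\gamma)$, where $\pi$ is the quasi-regular unitary representation.
For a large integer $j$, the set
\[
F=\{\gamma:\mu^j(\gamma)\leqslant e^{-(H-\epsilon)j},\ |\kappa(\gamma)-j\lambda|\leqslant\epsilon j\}
\]
has $\mu^j(F)=1-\epsilon'$ with $\epsilon'\leqslant\epsilon$.

As $P$ is amenable, $\|\pi(\one_F)\|$ is at most the norm of convolution by $\one_F$ on $\ell^2(\Gamma)$.
We bound the latter by the Schur test with the Harish-Chandra function $\Xi$.
Recall that $\int_K\Xi(gkg')\,dk=\Xi(g)\Xi(g')$, and that $\Xi(a_t)\leqslant C(1+|t|)^Ce^{-\rho(t)}$ on $\fa^+$.
See \cite[Chapter VII]{Kna}.
Let $B=\{g:|\kappa(g)-j\lambda|\leqslant\epsilon j+1\}$.
Since $\Gamma$ is discrete,
\[
\sum_{\gamma\in F}\Xi(\gamma g')\leqslant C\int_B\Xi(gg')\,dg=C\,\Xi(g')\int_B\Xi(g)\,dg\leqslant e^{(H/2+C\epsilon)j}\,\Xi(g').
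\]
The same holds for $F^{-1}$, so $\|\pi(\one_F)\|\leqslant e^{(H/2+C\epsilon)j}$.
Also $J_\gamma^{1/2}\leqslant e^{(H/2+C\epsilon)j}$ for $\gamma\in F$.
By positivity, the part of $\mathcal T_{\mu^j}$ that comes from $F$ has norm at most $e^{C\epsilon j}$ on $L^2$.
The remaining part has norm at most $\epsilon'e^{Cj}$.

For $1/p=1-\vartheta/2$, the Riesz-Thorin theorem now gives
\[
\|\mathcal T_{\mu^j}\|_{L^p\to L^p}\leqslant(1-\epsilon')^{1-\vartheta}e^{C\epsilon j\vartheta}+\epsilon'e^{Cj\vartheta}.
\]
At $\vartheta=0$ the right side equals one and has derivative $O(\epsilon j)$.
So it is at most $e^{C_1\epsilon j\vartheta}$ for some small $\vartheta>0$.
Since $p\vartheta=2(p-1)$, iteration gives $\int Z_n^p\leqslant C_\epsilon e^{2C_1\epsilon(p-1)n}$.
The integral of $Z_n$ over $\{Z_n>e^{3C_1\epsilon n}\}$ is thus at most $C_\epsilon e^{-C_1\epsilon(p-1)n}$.
As $\epsilon$ is arbitrary, this proves the lemma for $\mu$.
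The hypothesis $h\geqslant H$ is unchanged by reflection.
\end{proof}

\subsection{Decorrelation in mixed directions}
If $t$ is mixed, then $a_t$ expands one root group in $N$ and one in $N^-$, and these two groups commute.
Moving along the first changes only $\xi^-$, and moving along the second changes only $\xi^+$.
The next lemma plays this off against the independence of the past and the future.

\begin{lemma}\label{l:decorrelate}
For every $\Lambda\geqslant1$ there are $C,c>0$ with the following property.
Let $D\geqslant1$, let $t$ be $D$-mixed, and let $|t|,|t'|\leqslant\Lambda D$.
Let $F=a_t\varphi\cdot a_{t'}\psi$, where $\varphi,\psi\in\cC$ and $m(\varphi)=0$.
If $\Psi^-$ and $\Psi^+$ are functions of the past and of the future respectively, both bounded by one, then
\[
\big|\E\big[\Psi^-\Psi^+\,(F(\bx)-m(F))\big]\big|\leqslant Ce^{-cD}\|\varphi\|\|\psi\|.
\]
\end{lemma}

\begin{proof}
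We may assume that $D$ is large and that $\|\varphi\|=\|\psi\|=1$.
It suffices to treat two cases: $\psi=1$, and $|t-t'|\geqslant\epsilon_0D$ for an arbitrary fixed $\epsilon_0>0$.
Indeed, if $|t-t'|<\epsilon_0D$ and $\epsilon_0$ is small, we apply the first case to $\varphi\cdot a_{t'-t}\psi-m(F)$, which has norm at most $Ce^{C\epsilon_0D}$.
In both cases $m(F)$ is exponentially small, so we only have to bound $\E[\Psi^-\Psi^+F(\bx)]$.

\emph{Step 1: a fourfold correlation.}
Take simple roots with $\alpha(t)\leqslant-D$ and $\beta(t)\geqslant D$, and unit root vectors $Y_\alpha$ and $Y_{-\beta}$.
These commute, since $\alpha-\beta$ is neither zero nor a root.
Let $u=\exp(sY_\alpha)$ and $v=\exp(s'Y_{-\beta})$, with $s,s'$ independent and uniform in $[0,e^{-D/2}]$.
Taking independent copies, define
\[
\square(x)=\E\prod_{i,j\in\{1,2\}}F(xu_iv_j)\geqslant0.
\]
We claim that
\begin{equation}\label{e:box}
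m(\square)\leqslant Ce^{-c_0D}
\end{equation}
for some $c_0>0$.
Outside an event of probability $Ce^{-D/4}$, both $|s_1-s_2|$ and $|s_1'-s_2'|$ exceed $e^{-3D/4}$.
Conjugation by $a_{-t}$ multiplies these parameters by at least $e^D$.
So $g_0=u_1v_1a_t$ satisfies $|g_0^{-1}u_iv_ja_t|\geqslant cD$ for $(i,j)\neq(1,1)$.
The two root groups lie in the unipotent group attached to some Weyl chamber.
The Iwasawa projection for that chamber gives $|g_0^{-1}u_iv_ja_{t'}|\geqslant|t-t'|$ for all $i,j$.
Thus in both cases the factor $g_0\varphi$ is at distance at least $cD$ from all other non-constant factors.
Lemma~\ref{l:mixing} proves \eqref{e:box}.

\emph{Step 2: passing to bounded densities.}
Fix a small $\epsilon>0$.
Let $\zeta^\pm$ be independent Lebesgue random flags, and put $\tilde\xi^\pm=w_{\pm n}\zeta^\pm$, where $n=\lceil C_1D\rceil$.
The function $F$ is $Ce^{C\Lambda D}$-Lipschitz.
Choose $C_1$ large in terms of $\Lambda$.
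By (R2), (R3) and (G1), outside an event of probability exponentially small in $D$,
\[
|g(\tilde\xi^-,\tilde\xi^+)|\leqslant\epsilon D-1\quad\text{and}\quad|F(\Gamma g(\tilde\xi^-,\tilde\xi^+))-F(\bx)|\leqslant e^{-D}.
\]
By Lemma~\ref{l:density}, we may also discard the events on which the density of the law of $\tilde\xi^\pm$, evaluated at $\tilde\xi^\pm$, exceeds $e^{\epsilon D}$.
What remains of the law of $\tilde\xi^\pm$, weighted by $\Psi^\pm$, has a signed density bounded by $e^{\epsilon D}$.
The two sides are independent.
Finally, $F$ is $C$-Lipschitz along $A$-orbits.
So we may translate by $a_s$ and average over $|s|\leqslant e^{-\epsilon D}$, at a cost $Ce^{-\epsilon D}$.

By (G2), our expectation is therefore equal, up to an exponentially small error, to
\[
I=\int_{|g|\leqslant\epsilon D}f_1(g)f_2(g)F(\Gamma g)\,dg.
\]
Here $f_1$ is right $N^-$-invariant, $f_2$ is right $N$-invariant, and $|f_i(g)|\leqslant Ce^{C\epsilon D+C|g|}$.
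The constants here and in the next step do not depend on $\epsilon$.

\emph{Step 3: Cauchy-Schwarz.}
Right translation by $uv$ changes the domain of integration by a set of measure at most $Ce^{C\epsilon D-D/2}$.
Since $uv=vu$, it follows that
\[
I=\int_{|g|\leqslant\epsilon D}\E\big[f_1(gu)f_2(gv)F(\Gamma guv)\big]\,dg+O(e^{C\epsilon D-D/2}).
\]
Two applications of the Cauchy-Schwarz inequality bound the integrand by $Ce^{C\epsilon D}\square(\Gamma g)^{1/4}$.
The domain maps to $X$ with multiplicity at most $Ce^{C\epsilon D}$.
By H\"older's inequality and \eqref{e:box},
\[
|I|\leqslant Ce^{C\epsilon D}\big(e^{-c_0D/4}+e^{-D/2}\big).
\]
A small enough $\epsilon$ completes the proof.
\end{proof}

We will need to let $t$ and $t'$ be random.

\begin{proposition}\label{p:random}
For every $\Lambda\geqslant1$ there are $C,c>0$ with the following property.
Let $D\geqslant1$, and let $\varphi,\psi\in\cC$ with $m(\varphi)=0$.
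Let $\Psi,t,t'$ be random, with $|\Psi|\leqslant1$.
Suppose that wherever $\Psi\neq0$, the vector $t$ is $D$-mixed with $|t|\leqslant\Lambda D$, and either $|t'|\leqslant\Lambda D$ or $-t'$ is $D$-deep.
Put $F=a_t\varphi\cdot a_{t'}\psi$.
Then
\[
\big|\E\big[\Psi\,(F(\bx)-m(F))\big]\big|\leqslant Ce^{-cD}\|\varphi\|\|\psi\|
\]
in each of the following cases:
\begin{itemize}
\item[(i)] $\Psi,t,t'$ are functions of the past;
\item[(ii)] $\psi=1$, and $\Psi,t$ are functions of $(\gamma_i)_{i>-cD}$.
\end{itemize}
\end{proposition}

\begin{proof}
Normalise $\|\varphi\|=\|\psi\|=1$.
Consider (i) on the event $|t'|\leqslant\Lambda D$.
Round $(t,t')$ to an $e^{-\epsilon D}$-net in the set of allowed values.
This costs $Ce^{-\epsilon D}$ and leaves at most $(C\Lambda De^{\epsilon D})^{2r}$ values.
Apply Lemma~\ref{l:decorrelate} to each value, and take $\epsilon$ small.

On the event $|t'|>\Lambda D$, the vector $-t'$ is $D$-deep.
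Then $|t-t'|\geqslant cD$, so $m(F)$ is exponentially small.
By \eqref{e:past}, we may replace $\psi(\bx a_{t'})$ by a function of the past and absorb it into $\Psi$.
This returns us to the previous situation, with $\psi=1$.

For (ii), round $t$ in the same way, and also sum over the values of the steps with $-cD<i\leqslant0$.
There are at most $C^{cD+1}$ such values.
Once they are fixed, $\Psi$ and $t$ are functions of the future and Lemma~\ref{l:decorrelate} applies.
For small $c$ the sum is still exponentially small.
\end{proof}

\subsection{Equidistribution away from the path}

\begin{proposition}\label{p:tube}
There are $C,c>0$ with the following property.
Let $\varphi,\psi\in\cC$ with $m(\varphi)=0$.
For $n\in\R$ and $z\in\fh$, put $\mathcal E=C\exp\big(-c|z|^2/(1+|n|+|z|)\big)$.
Then
\[
|\mh(a_{n\lambda+z}\varphi)|\leqslant\mathcal E\|\varphi\|.
\]
If moreover $n\geqslant0$, $n'\leqslant n$, and $z'\in\fh$ has $|z'|\leqslant10|z|$, then
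\[
\big|(\mh-m)(a_{n\lambda+z}\varphi\cdot a_{n'\lambda+z'}\psi)\big|\leqslant\mathcal E\|\varphi\|\|\psi\|.
\]
\end{proposition}

\begin{proof}
We may assume that $|z|$ is large.
After a bounded translation of $\varphi$ and $\psi$, we may also assume that $n\in\Z$.
Write
\[
\mh(a_{n\lambda+z}\varphi)=\int_{-C}^0\E\big[\one_{\{\tau_0>-s\}}\varphi(\bx_na_{z+\Delta})\big]\,ds,\qquad\Delta=(s+n)\lambda-\sigma_n.
\]
Fix a small $\epsilon>0$.
By \eqref{e:path}, the event $|\Delta|>\epsilon|z|$ has probability at most $\mathcal E$.
Off this event, $z+\Delta$ is $D$-mixed with $D$ a fixed multiple of $|z|$.

If $n\geqslant0$, then $\tau_0$ and $\Delta$ are functions of the past of $\theta^n\omega$, and we apply Proposition~\ref{p:random}(i).
For the second assertion we take $t'=(n'-n)\lambda+z'+\Delta$.
For a fixed large $\Lambda$, either $|t'|\leqslant\Lambda D$ or $-t'$ is $D$-deep, as required.

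If $n<0$, let $j=\lfloor cD\rfloor$ with $c$ from Proposition~\ref{p:random}(ii), and resample all steps of index at most $n-j$.
By (R2), for $i>n-j$ this changes $\sigma_i-\sigma_{i-1}$ by at most $Ce^{-c(i-n+j)}$ in mean.
By \eqref{e:path}, the maxima that define $\tau_0$ are attained at times after $-j/2$, except with probability $Ce^{-cj}$.
So $\sigma_n$ and $\tau_0$ are within $Ce^{-cj}$ in $L^1$ of their conditional expectations given $(\gamma_i)_{i>n-j}$.
Substituting these conditional expectations changes the integral above by at most $Ce^{-cj}\|\varphi\|$.
We then discard the event that the new $\Delta$ has norm above $2\epsilon|z|$, and apply Proposition~\ref{p:random}(ii) to $\theta^n\omega$.
\end{proof}

Taking $n=0$ shows that the integral $b(\varphi)$ of Definition~\ref{d:balance} converges absolutely.

\subsection{Balance}
Fix $\varphi\in\cC$ with $m(\varphi)=0$.
In this subsection constants may depend on $\varphi$.
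For $W\geqslant1$, define
\[
\cB_n=\{s\lambda+z:n\leqslant s\leqslant2n,\ z\in\fh,\ |z|\leqslant W\sqrt n\},\qquad S_n(x)=\int_{\cB_n}\varphi(xa_t)\,dt.
\]
The volume of $\cB_n$ is a constant times $n^{(r+1)/2}$.
For $r\leqslant3$ this is $O(n^2)$, which is the reason for our assumption on the rank.

\begin{lemma}\label{l:moments}
Suppose that $r\leqslant3$.
Uniformly for $|t_0|\leqslant1$,
\[
\E\,S_n(\bx a_{t_0})^2\leqslant C_Wn^2\qquad\text{and}\qquad\lim_{W\to\infty}\limsup_{n\to\infty}\Big|\frac1n\E\,S_n(\bx a_{t_0})-b(\varphi)\Big|=0.
\]
\end{lemma}

\begin{proof}
Apply \eqref{e:slabs} to $\cB=\cB_n+t_0$.
Except with probability $Ce^{-cn}$, only the terms with $0\leqslant k\leqslant3n$ are non-zero.
So we may keep just these terms.
The indicators in the $k$-th term are functions of the past of $\theta^k\omega$.
They vanish unless $|\ell(y)|\leqslant C$, and such a $y$ is $c|y|$-mixed when it is large.

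We first estimate the mean.
By Proposition~\ref{p:random}(i), the expectation of each integrand is at most $Ce^{-c|y|}$ in absolute value.
So the range $|y|>R$ contributes at most $Cne^{-cR}$, uniformly in $W$.
For $|y|\leqslant R$, we get from \eqref{e:path} that
\[
\sum_{k=0}^{3n}\E\big|\one_{\cB}(\sigma_k+y)-\one_{[n,2n]}(k)\big|\leqslant Cne^{-cW^2}+o(n).
\]
On the other hand, $b(\varphi)=\int_{\fa}\E[\one_{\{-\tau_k<\ell(y)\leqslant0\}}\varphi(\bx_ka_y)]\,dy$ for every $k$.
So the upper limit in the lemma is at most $Ce^{-cR}+CR^{r-1}e^{-cW^2}$.
Let $W\to\infty$ and then $R\to\infty$.

For the second moment, split the sum into parts $S^{(i)}$, $i\geqslant0$, on which $2^i\leqslant1+|y|<2^{i+1}$.
Then $S^{(i)}$ is the integral of $\varphi(\bx a_t)$ over a random set $\cB^{(i)}\subset\cB$.
Expand its square as a sum over $k,k'$ of integrals over $y,y'$.
By symmetry, consider $k'\leqslant k$.
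The product of the two values of $\varphi$ is
\[
\varphi(\bx_ka_y)\,\varphi(\bx_ka_{t'}),\qquad t'=\sigma_{k'}-\sigma_k+y'.
\]
For large $i$, the vector $y$ is $D$-mixed with $D=c2^i$.
Fix a large $C_1$.
If $k-k'\leqslant C_1D$, then $|t'|\leqslant CD$.
Otherwise $-t'$ is $D$-deep except with probability $Ce^{-cD}$, by \eqref{e:path}.
By Proposition~\ref{p:random}(i), replacing the product by its $m$-average costs $Ce^{-cD}$ for each $k,k',y,y'$.
For bounded $i$ the same conclusion is trivial.
Hence, using Lemma~\ref{l:mixing},
\[
\E(S^{(i)})^2\leqslant Cn^2e^{-c2^i}+\E\iint_{\cB^{(i)}\times\cB^{(i)}}|m(a_{t_1}\varphi\cdot a_{t_2}\varphi)|\,dt_1dt_2\leqslant Cn^2e^{-c2^i}+C\,\E\vol\cB^{(i)}.
\]

We always have $\vol\cB^{(i)}\leqslant Cn2^{i(r-1)}\leqslant Cn4^i$.
If $2^i$ exceeds a large multiple of $W\sqrt n$, then $\cB^{(i)}$ is empty unless $\max_{0\leqslant k\leqslant3n}|\sigma_k-k\lambda|\geqslant c2^i$.
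This event has probability at most $Cn4^{-i}$, and $\vol\cB\leqslant C_Wn^2$.
So
\[
\|S^{(i)}\|_{L^2}\leqslant Cne^{-c2^i}+C_W\min\{n^{1/2}2^i,\ n^{3/2}2^{-i}\}.
\]
The sum over $i$ is at most $C_Wn$.
\end{proof}

\begin{proposition}\label{p:balance}
If $r\leqslant3$ and $\nu$ is absolutely continuous, then $\mu$ has the balance property.
\end{proposition}

\begin{proof}
Fix $W$, and let $\overline S_J=J^{-1}\sum_{j=1}^J4^{-j}S_{4^j}$.
By Lemma~\ref{l:mixing}, $m(S_n^2)\leqslant C\vol\cB_n\leqslant C_Wn^2$.
For $j'<j$, the boxes $\cB_{4^{j'}}$ and $\cB_{4^j}$ are at distance at least $c4^j$, so the cross terms are summable.
Thus $m(\overline S_J^2)=O(1/J)$.

Choose $t_0$ and $u$ uniformly in the unit balls of $\fa$ and $N$, independently of everything else.
Write $g(\xi^-,\xi^+)=k^-vM$.
Given $k^-$, the law of $v$ is absolutely continuous on $N^-$.
Multiplication $N^-\times A\times N\times M\to G$ is an open embedding.
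So the law of $\Gamma k^-va_{t_0}uM$ is absolutely continuous on $X/M$, and the value of $\overline S_J$ at this point tends to zero in probability.
Points of $\cB_n$ are $cn$-deep for large $n$.
By \eqref{e:contract}, removing $u$ therefore changes $S_n$ by $o(1)$.

Hence $\overline S_J(\bx a_{t_0})\to0$ in probability.
These variables are bounded in $L^2$ by Lemma~\ref{l:moments}, so their means tend to zero.
Letting $W\to\infty$ in the same lemma gives $b(\varphi)=0$.
\end{proof}

In rank two, the standing assumption on the entropy is enough.

\begin{proposition}\label{p:balance-two}
If $r=2$ and $h\geqslant H$, then $\mu$ has the balance property.
\end{proposition}

\begin{proof}
We first show that most of $\mu^j*\Leb$ has polynomially bounded density.
Compare a sum over $\Gamma$ with an integral over $G$, and use $\int_KJ_{kg}(\xi)\,dk=1$.
This gives, for $R\geqslant1$ and all $\xi$,
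\begin{equation}\label{e:count}
\sum_{|\gamma|\leqslant R}e^{-2\rho(\kappa(\gamma))}J_\gamma(\xi)\leqslant C\int_{|g|\leqslant R+1}e^{-2\rho(\kappa(g))}\,dg\leqslant CR^r.
\end{equation}
If $\gamma=k_1a_{\kappa(\gamma)}k_2$, then $|\kappa(\gamma)-\sigma(\gamma,\xi)|\leqslant C+C|g(k_2^{-1}P^-,\xi)|$.
Integrating against $\nu$ and using (R3), we get $|\E\,\kappa(w_j)-j\lambda|\leqslant C$.
So the variable
\[
Y=-\log\mu^j(w_j)-2\rho(\kappa(w_j))
\]
has mean at least $jh-jH-C\geqslant-C$.
Integrating \eqref{e:count} over $\xi$ gives $\E\,e^Y\leqslant Cj^r$.
So the positive part of $Y$ has mean at most $C\log j$, and hence so does the negative part.
By Markov's inequality, $\mu^j(w_j)\leqslant j^{C_1}e^{-2\rho(\kappa(w_j))}$ with probability at least $1-C/C_1$.
On this event, the law of $w_j\zeta$, for an independent Lebesgue random flag $\zeta$, has density at most $Cj^{C_1+r}$ by \eqref{e:count}.
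The same holds for $w_{-j}$.

Now suppose that $b(\varphi)=1$, and let $t_0$ be uniform in the unit ball of $\fa$.
By Lemma~\ref{l:moments} and the Paley-Zygmund inequality, there are $W$ and $p>0$ such that $|S_n(\bx a_{t_0})|\geqslant n/4$ with probability at least $p$, for all large $n$.
Replace $\xi^\pm$ by $\tilde\xi^\pm=w_{\pm j}\zeta^\pm$ as in Lemma~\ref{l:decorrelate}, with $j$ a large fixed multiple of $n$.
Discard events of total probability at most $p/2$.
We may then assume that $|g(\tilde\xi^-,\tilde\xi^+)|$ is bounded, that the replacement changes $S_n$ by at most one, and that the density bounds above hold.
By (G2), there is $C_2$ such that for all large $n$
\begin{equation}\label{e:poly}
m\{|S_n|\geqslant n/5\}\geqslant n^{-C_2}.
\end{equation}

On the other hand, expand $m(S_n^{2k})$ as an integral over $\cB_n^{2k}$.
By Lemma~\ref{l:mixing}, the tuples in which some point is at distance more than $(\log n)^2$ from all the others contribute $o(1)$.
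The other tuples form at most $k$ clusters.
So $m(S_n^{2k})\leqslant C_kn^{3k/2}(\log n)^{C_k}$.
For $k>2C_2$ this contradicts \eqref{e:poly}.
\end{proof}

\subsection{Absorption}
Assume now that $\mu$ has the balance property.
Let $\varphi\in\cC$ be non-negative with $\|\varphi\|\leqslant e^T$, where $T\geqslant1$.
By Proposition~\ref{p:tube}, for large $C_1$ the range $|z|>C_1T$ contributes $O(e^{-T})$ to $b(\varphi)$.
Since $b(\varphi)=0$ and $\varphi\geqslant0$, we get
\begin{equation}\label{e:positive}
\int_{|z|\leqslant T}\mh(a_z\varphi)\,dz\leqslant C\big(T^{r-1}m(\varphi)+e^{-T}\big).
\end{equation}

\begin{lemma}\label{l:balls}
If $\mu$ has the balance property, then every ball $B\subset\cF$ of radius $\varrho\leqslant1/2$ satisfies
\[
\nu(B)+\hat\nu(B)\leqslant C|\log\varrho|^r\Leb(B).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ and $T$ be as above.
Except with probability $Ce^{-2T}$, every $t$ in the unit ball has $|n(t)|\leqslant CT$.
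On that event, formula \eqref{e:slabs} for the unit ball involves only $|k|\leqslant CT$ and $|y|\leqslant CT$.
By stationarity and \eqref{e:positive}, used with a multiple of $T$,
\begin{equation}\label{e:unit}
\E\int_{|t|\leqslant1}\varphi(\bx a_t)\,dt\leqslant C\big(T^rm(\varphi)+e^{-T}\big).
\end{equation}

By (R3) for $\mu$ and $\hat\mu$, there is $R_0$ such that $|g(\xi^-,\xi^+)|\leqslant R_0$ has conditional probability at least $1/2$ given either flag.
Let $\vartheta\geqslant0$ be a fixed smooth, compactly supported, bi-$K$-invariant function that equals one on $\{|g|\leqslant R_0+1\}$.
Let $\chi$ be a bump function on $\cF$ that equals one on $B$ and is supported in the double of $B$.
Put $\varphi(\Gamma g)=\sum_\gamma\vartheta(\gamma g)\chi(\gamma gP)$.
Then $m(\varphi)\leqslant C\Leb(B)$ and $\|\varphi\|\leqslant\varrho^{-C}$, while the left side of \eqref{e:unit} is at least $c\,\nu(B)$.
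Taking $T$ to be a large multiple of $|\log\varrho|$ proves the bound for $\nu$.
For $\hat\nu$, use $P^-$ in place of $P$.
\end{proof}

\begin{proposition}\label{p:absorb}
If $\mu$ has the balance property, then $\mu$ and $\hat\mu$ both have the absorption property.
\end{proposition}

\begin{proof}
Balance is used only through Lemma~\ref{l:balls}, so the proof for $\hat\mu$ is the same as for $\mu$.
We may assume that $T$ is large.

\emph{Step 1: part (a).}
For large $C_1$, the $e^{-C_1T}$-neighbourhood of $E_R(t)$ lies in $E_{R+1}(t)$.
By Lemma~\ref{l:balls}, it is enough to show that $\Leb(E_{R+1}(t))\leqslant C\delta^q$.
Cover $\cF$ by finitely many sets $k_iBP$, where $k_i\in K$ and $B$ is the unit ball of $N^-$.
For $\xi=k_ivP$ with $v\in B$, we have $k(\xi)=k_ivp$ with $p\in P$ bounded.
As $t\in\fa^+$, the element $a_{-t}pa_t$ is bounded too.
So it suffices to show that for fixed $R'$ and all $x\in X$
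\begin{equation}\label{e:plaque}
\int_B\one_{\Omega_{R'}}(xva_t)\,dv\leqslant C\delta^q.
\end{equation}
For $t=0$, only boundedly many lifts $g$ of $x$ contribute, and they lie in a fixed compact set.
The maps $v\mapsto gvQ$ are submersions, so \eqref{e:plaque} holds in this case.
In general, $a_tBa_{-t}$ is bounded uniformly in $t\in\fa^+$.
So for a fixed larger ball $B'$, the left side of \eqref{e:plaque} is at most
\[
C\int_{B'}\int_B\one_{\Omega_{R'}}(xva_tv')\,dv'\,dv.
\]
Now apply the case $t=0$ to the inner integral.

\emph{Step 2: rational points carry too little mass.}
We show that there is $\epsilon>0$, independent of $R$, such that
\begin{equation}\label{e:short}
V_R(t)\leqslant Ce^{-cT}\qquad\text{for }|t|\leqslant\epsilon T.
\end{equation}
Let $\nu_Q$ be the image of $\nu$ in $G/Q$, and let $B$ now be the ball of radius $R\delta$ about $eQ$.
Let $n=\lfloor\epsilon_0T\rfloor$, let $\gamma\in\Gamma$ have $|\gamma|\leqslant\epsilon_0T$, and put $g=w_n^{-1}\gamma^{-1}$.
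Since $\mu$ is finitely supported, we always have $|g|\leqslant C\epsilon_0T$.
Fix $\epsilon_0$ so small that for large $T$ the Jacobian of $g$ varies by a bounded factor on the double $2B$, and the $\delta^2$-neighbourhood of $gB$ lies in $g(2B)$.
Stationarity and Lemma~\ref{l:balls} give
\[
\nu_Q(\gamma^{-1}B)=\E\,\nu_Q(gB)\leqslant CT^r\delta^q\,\E\Jac_Q(g,eQ).
\]
By \eqref{e:cusp}, this Jacobian is always bounded.
By the chain rule and \eqref{e:cusp} again, it is also at most $C\Jac_Q(w_n^{-1},\gamma^{-1}Q)$.
Since $\rho_Q(\iota\lambda)>0$, the estimate \eqref{e:azuma} for $\hat\mu$ shows that the latter is at most $Ce^{-cn}$, except with probability $Ce^{-cn}$.
Hence
\[
\nu_Q(\gamma^{-1}B)\leqslant CT^r\delta^qe^{-c\epsilon_0T}.
\]
If $\xi\in E_R(t)$, then the image of $\xi$ in $G/Q$ lies in $\gamma^{-1}B$ for some $\gamma$ with $|\gamma|\leqslant|t|+R$.
For $|t|\leqslant\epsilon T$ there are at most $Ce^{C\epsilon T}$ such $\gamma$.
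A small enough $\epsilon$ gives \eqref{e:short}.

\emph{Step 3: propagation along the drift.}
For $\gamma\in\Gamma$ we have, modulo $M$,
\[
\Gamma k(\gamma\xi)a_t=\Gamma k(\xi)\,u\,a_{t-\sigma(\gamma,\xi)}
\]
with $u\in N$ and $|u|\leqslant2|\gamma|$.
By \eqref{e:contract}, there is $C_2$ such that for $n\geqslant1$ and every $C_2n$-deep $t$,
\begin{equation}\label{e:step}
w_n\xi\in E_R(t)\ \text{ and }\ |t-\sigma(w_n,\xi)-t'|\leqslant1\quad\Longrightarrow\quad t'\in\fa^+\ \text{ and }\ \xi\in E_{R+2}(t').
\end{equation}
Take $n=\lfloor\epsilon_1T\rfloor$ and a $C_2n$-deep $t$ with $|t|=O(T)$.
Use $\nu=\mu^n*\nu$, and let $t'$ run through a $1$-net in the ball of radius $Cn$ about $t$.
The bound \eqref{e:azuma} is uniform in $\xi$.
Together with part (a), it gives for each fixed $\epsilon_2>0$
\begin{equation}\label{e:iterate}
V_R(t)\leqslant Ce^{-cT}+CT^r\sup\{V_{R+2}(t'):|t-n\lambda-t'|\leqslant\epsilon_2T\}.
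\end{equation}

Let $s_0=\epsilon/(2|\lambda|)$.
Choose $\epsilon_1\leqslant\min\{s_0,\epsilon/2\}$ so small that every point within $\epsilon_1T$ of the ray $\{s\lambda:s\geqslant s_0T\}$ is $C_2n$-deep.
Then choose $\epsilon_2$ with $(2L/\epsilon_1+2)\epsilon_2\leqslant\epsilon_1$.
Start from $t$ with $|t-LT\lambda|\leqslant\epsilon_2T$.
Apply \eqref{e:iterate} $j$ times, where $j$ is the least non-negative integer with $LT-jn\leqslant s_0T$.
We have $j\leqslant2L/\epsilon_1+1$, so the accumulated deviation never exceeds $\epsilon_1T$, and each application is legitimate.
All the final points have norm at most $\epsilon T$.
So \eqref{e:short}, with $R+2j$ in place of $R$, proves part (b).
\end{proof}

\section{Singularity}

We now show that balance cannot hold.
This part of the argument works in every rank $r\geqslant2$.

\begin{proposition}\label{p:unbalanced}
If $h\geqslant H$, then $\mu$ does not have the balance property.
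\end{proposition}

Suppose that it does.
Then $\mu$ and $\hat\mu$ have the absorption property, by Proposition~\ref{p:absorb}.
Let $T\to\infty$ through the integers, with $\delta=e^{-T}$ as before.
Periodising a bump function as in Lemma~\ref{l:balls}, we obtain $\varphi_T\in\cC$ with
\[
0\leqslant\varphi_T\leqslant C\delta^{-q}\one_{\Omega_1},\qquad m(\varphi_T)=1,\qquad\|\varphi_T\|\leqslant e^{C_0T}.
\]
We fix a large $L$, and put $L'=L^{2/3}$.
Every requirement on the size of $L$ below involves only $C_0$ and constants that do not depend on $L$.
In particular, points within $6L'T$ of $LT\lambda$ are $cLT$-deep.

\subsection{One obstacle}
For a function $\chi$ on $\fa$, put
\[
\Phi_\chi=\int_{\fa}\chi(s)\,a_{T(L\lambda+s)}\varphi_T\,ds,\qquad I_T(\chi)=\int_{\cF}\Phi_\chi(\Gamma k(\xi))\,d\nu(\xi).
\]
Thus $I_T$ is a positive measure on $\fa$.
The next lemma says that the conditional expectation of $\Phi_\chi(\bx)$ given the past is almost constant.

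\begin{lemma}\label{l:forget}
The $I_T$-mass of $\{|s|\leqslant3L'\}$ stays bounded as $T\to\infty$.
Moreover,
\[
\int_{\cF}\Phi_\chi(\Gamma g(\eta,\xi)a_{t_0})\,d\nu(\xi)=I_T(\chi)+o(1),
\]
uniformly for $\eta\in\cF^-$, for bounded $t_0\in\fa$, and for $\chi$ of bounded Lipschitz norm supported in $\{|s|\leqslant2L'+1\}$.
\end{lemma}

\begin{proof}
Call $\xi$ \emph{bad} if $|g(\eta,\xi)|>\sqrt T$.
By (R2), (R3) and (G1), the probability that $w_T\xi$ is bad is at most $Ce^{-c\sqrt T}$, uniformly in $\xi$ and $\eta$.
Combine this with $\nu=\mu^T*\nu$, the implication \eqref{e:step}, and part (a) of absorption.
For $|t-LT\lambda|\leqslant6L'T$ we get
\begin{equation}\label{e:bad}
\delta^{-q}\,\nu\{\xi\in E_2(t):\xi\text{ is bad}\}\leqslant CT^{2r}e^{-c\sqrt T}.
\end{equation}

Now let $|t-LT\lambda|\leqslant4L'T$, and consider $\int\varphi_T(\Gamma g(\eta,\xi)a_{t_0+t})\,d\nu(\xi)$.
By (R3), for a constant $C_1$ independent of $L$, the flags with $|g(\eta,\xi)|>C_1T$ contribute $o(1)$.
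For the others, write $g(\eta,\xi)=k(\xi)ua_{p}M$ with $u\in N$ and $p=p(\xi)\in\fa$.
Then $|u|,|p|\leqslant2|g(\eta,\xi)|$.
As $L$ is large, \eqref{e:contract} gives
\[
\varphi_T(\Gamma g(\eta,\xi)a_{t_0+t})=\varphi_T(\Gamma k(\xi)a_{p+t_0+t})+O(e^{-T}).
\]
Round $p+t_0$ to a $1$-net, which has $O(T^r)$ points.
Then \eqref{e:bad} shows that the bad flags contribute $o(1)$.
They also contribute $o(1)$ to $\int\varphi_T(\Gamma k(\xi)a_t)\,d\nu(\xi)$.
Put $\epsilon(\xi)=0$ if $\xi$ is bad, and $\epsilon(\xi)=(p+t_0)/T$ otherwise.
For bounded $\chi$ supported in $\{|s|\leqslant4L'\}$, we have shown that
\begin{equation}\label{e:wobble}
\int\Phi_\chi(\Gamma g(\eta,\xi)a_{t_0})\,d\nu(\xi)=\int\Phi_{\chi(\cdot-\epsilon(\xi))}(\Gamma k(\xi))\,d\nu(\xi)+o(1),\qquad|\epsilon(\xi)|\leqslant CT^{-1/2}.
\end{equation}

Take $\chi\geqslant0$ equal to one on $\{|s|\leqslant3L'+2\}$ and supported in $\{|s|\leqslant4L'-1\}$.
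Note that $a_{Tz}\Phi_\chi=\Phi_{\chi(\cdot-z)}$.
For $z\in\fh$ with $|z|\leqslant1$, it follows from \eqref{e:wobble} that
\[
\mh(a_{Tz}\Phi_\chi)\geqslant I_T\{|s|\leqslant3L'\}-o(1).
\]
By \eqref{e:positive}, used with $CLT$ in place of $T$, the integral of the left side over $|z|\leqslant1$ is bounded.
This proves the first assertion.
The second follows from the first and \eqref{e:wobble}.
\end{proof}

By part (b) of absorption, the density of $I_T$ tends to zero uniformly on some ball about the origin.
Fix a smooth probability density $\chi$ supported in this ball and in the unit ball.
Define two functions of mean zero in $\cC$,
\[
f_T^+=\Phi_\chi-1,\qquad f_T^-=a_{-LT\lambda}k_0\varphi_T-1,
\]
and their \emph{profiles}
\[
p_T^\pm(z)=\mh(a_{Tz}f_T^\pm)\geqslant-1\qquad(z\in\fh).
\]

For $|z|\geqslant L'/2$ we have $|z|^2/(L+|z|)\geqslant c|z|^{1/2}$, with $c$ independent of $L$.
When $L$ is large, the gain $\exp(-cT|z|^{1/2})$ in Proposition~\ref{p:tube} therefore outweighs a factor $e^{2C_0T}$.
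As $f_T^+$ is an average of translates of $\varphi_T-1$, we obtain
\begin{equation}\label{e:tails}
|p_T^\pm(z)|\leqslant C\exp(-cT|z|^{1/2})\qquad\text{for }|z|\geqslant L'.
\end{equation}

For $|z|\leqslant2L'$, Lemma~\ref{l:forget} gives $p_T^+(z)=I_T(\chi(\cdot-z))-1+o(1)$.
The main term is bounded and Lipschitz in $z$, uniformly in $T$.
So along a subsequence $p_T^+$ converges uniformly to a continuous function $p^+$ supported in $\{|z|\leqslant L'\}$.
By the choice of $\chi$,
\begin{equation}\label{e:plus}
p^+(0)=-1.
\end{equation}

Balance gives $\int p_T^-\,dz=0$.
Together with $p_T^-\geqslant-1$ and \eqref{e:tails}, this bounds $p_T^-$ in $L^1(\fh)$.
So along a further subsequence $p_T^-\,dz$ converges weakly to a finite signed measure $p^-$ supported in $\{|z|\leqslant L'\}$.
For $|t+LT\lambda|\leqslant T$, the estimate \eqref{e:past} gives
\[
\E\,(k_0\varphi_T)(\bx a_t)=\E\,\varphi_T(\Gamma k^-k_0a_{-\iota t})+o(1).
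\]
The flag $k^-k_0P$ has law $\hat\nu$.
By part (b) of absorption for $\hat\mu$, the right side tends to zero uniformly for $|t+LT\lambda|\leqslant cT$.
Hence
\begin{equation}\label{e:minus}
p^-=-dz\quad\text{on a neighbourhood of the origin.}
\end{equation}

\subsection{Two obstacles}

\begin{proof}[Proof of Proposition~\ref{p:unbalanced}]
Fix $y\in\fh$ with $|y|\leqslant3L'$, and let
\[
F_T=f_T^+\cdot a_{Ty}f_T^-.
\]
By Lemma~\ref{l:mixing}, $|m(F_T)|\leqslant Ce^{2C_0T-cLT}\to0$.
Apply the second part of Proposition~\ref{p:tube} with $\varphi=\varphi_T-1$ and $\psi=k_0\varphi_T-1$.
As in \eqref{e:tails}, it gives
\[
|\mh(a_{Tz}F_T)-m(F_T)|\leqslant C\exp(-cT|z|^{1/2})\qquad\text{for }|z|\geqslant L'.
\]
So the identity $b(F_T)=0$ implies that
\begin{equation}\label{e:pair}
\int_{|z|\leqslant L'}\mh(a_{Tz}F_T)\,dz\longrightarrow0.
\end{equation}

Now let $|z|\leqslant L'$.
By definition,
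\[
\mh(a_{Tz}F_T)=\E\int_{-\tau_0}^0f_T^+(\bx a_{s\lambda+Tz})\,f_T^-(\bx a_{s\lambda+T(z+y)})\,ds.
\]
By \eqref{e:past}, we may replace $\bx$ by $\Gamma k^-$ in the second factor, with total error $O(e^{2C_0T-cLT})$.
That factor is then a function of the past, and it is at least $-1$.
The variable $\tau_0$ is also a function of the past.
By Lemma~\ref{l:forget}, the conditional expectation of the first factor given the past is $p^+(z)+o(1)$, uniformly.
Therefore
\[
\mh(a_{Tz}F_T)=p^+(z)\,p_T^-(z+y)+o(1)\big(2+p_T^-(z+y)\big),
\]
uniformly for $|z|\leqslant L'$.
Since $p_T^-$ is bounded in $L^1$, we may pass to the limit in \eqref{e:pair}.
We get
\[
\int_{\fh}p^+(z-y)\,dp^-(z)=0.
\]
For $|y|>3L'$ the same identity holds because the supports are disjoint.
So the convolution of $p^-$ with the reflection of $p^+$ vanishes identically.
Both have compact support, so their Fourier transforms are entire functions whose product is zero.
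One of them must vanish, which contradicts \eqref{e:plus} or \eqref{e:minus}.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:main} and~\ref{t:dimension}}
Let $r\in\{2,3\}$, and suppose that $\nu$ is not singular.
Its absolutely continuous part is stationary, so by uniqueness $\nu$ is absolutely continuous.
Lemma~\ref{l:entropy} gives $h\geqslant H$.
Then $\mu$ has the balance property by Proposition~\ref{p:balance}, contradicting Proposition~\ref{p:unbalanced}.
This proves Theorem~\ref{t:main}.

If $r=2$ and $h\geqslant H$, then Propositions~\ref{p:balance-two} and~\ref{p:unbalanced} contradict each other.
So $h<H$, and Lemma~\ref{l:entropy} completes the proof of Theorem~\ref{t:dimension}.

Finally, a simple group of rank at least two has property (T).
A discrete subgroup that is not cocompact is either a non-uniform lattice or has infinite covolume.
Corollary~\ref{c:simple} follows from Theorem~\ref{t:main} in the first case, and from the theorem of Kim-Zimmer in the second.

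\end{document}
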